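\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}

\title{Finite index solutions of fractional overdetermined problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, in every dimension and for every $s\in(0,1)$, the only domains that carry a finite index solution of Serrin's problem for $\Ds$ are balls. For an arbitrary smooth nonlinearity, a domain that carries a bounded solution of finite index is bounded or contains arbitrarily large balls. The proof rests on a nondegeneracy estimate for stable solutions that also applies to the fractional one-phase problem.
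\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq2$, $s\in(0,1)$, and $f\in C^\infty(\R)$. Let $\Omega\subset\R^n$ be an open set with nonempty smooth boundary and outward normal $\nu$. We allow $\Omega$ to be unbounded and disconnected and assume no uniform bounds on the geometry of $\partial\Omega$. Let $d=\operatorname{dist}(\,\cdot\,,\R^n\setminus\Omega)$. We study the overdetermined problem
\begin{align}\label{problem}
\begin{dcases}
\quad \Ds u=f(u)\qquad&\text{in $\Omega$},\\
\quad u>0&\text{in $\Omega$},\\
\quad u=0&\text{in $\R^n\setminus\Omega$, and}\\
\quad u/d^s=1&\text{on $\partial\Omega$}.
\end{dcases}
\end{align}
Here, $\Ds u(x)=\operatorname{p.v.}\int(u(x)-u(y))\,K(x-y)\,\mathrm{d}y$ with $K(z)=c_{n,s}\,|z|^{-n-2s}$, and the last condition is understood as a limit. Solutions are functions $u\in C(\R^n)\cap C^\infty(\Omega)$ for which
$$
\|u\|=\int_{\R^n}|u(x)|\,(1+|x|)^{-n-2s}\,\mathrm{d}x
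$$
is finite. The case $f=1$ is the fractional Serrin problem, the case $f(u)=\lambda\,u$ describes extremal domains for the first Dirichlet eigenvalue, and the case $f=0$ is the fractional one-phase problem.

For the Laplacian, bounded connected domains that carry a solution are balls by the theorem of J.~Serrin \cite{Serrin}. The classification of unbounded domains, proposed by H.~Berestycki, L.~Caffarelli, and L.~Nirenberg \cite{BCN}, has turned out to be much richer: besides cylinders, there are periodic tubes of Delaunay type; see \cite{Sicbaldi,DPW,FMW}. M.~Eichmair and T.~Koerber \cite{EK} have recently proved that, for the Laplacian and a positive constant $f$, balls are the only weakly stable solutions.

For \eqref{problem}, bounded domains have been treated by A.-L.~Dalibard and D.~G\'erard-Varet \cite{DGV} and by M.~Fall and S.~Jarohs \cite{FJ}. According to \cite[Theorem 1.2 and Remark 1.3]{FJ}, if $\Omega$ is bounded and
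\begin{align}\label{C1}
u/d^s\in C^1(\bar\Omega),
\end{align}
then $\Omega$ is a ball, and \eqref{C1} is automatic if $f=1$ or $s>1/2$. For unbounded domains, there are rigidity results when $\Omega$ is assumed to be an exterior domain \cite{SV} or an epigraph \cite{DSV}. Some assumption is needed, since cylinders over balls of the appropriate radius solve \eqref{problem} with $f=1$. In this paper, we make no assumption on the shape of $\Omega$ and ask instead that $u$ have finite Morse index.

To define the index, let $F'=f$ and $\gamma=\Gamma(1+s)^2$. Solutions of \eqref{problem} are critical points of
$$
J(v)=\frac14\iint(v(x)-v(y))^2\,K(x-y)-\int F(v)+\frac\gamma2\,|\{v>0\}|.
$$
Given $X\in C_c^\infty(\R^n,\R^n)$ with flow $\Phi_t$ and $\zeta\in C_c^\infty(\R^n)$, let $u_t=((1+t\,\zeta)\,u)\circ\Phi_t^{-1}$ and
$$
Q(X,\zeta)=\frac{d^2}{dt^2}\bigg|_{t=0}(J(u_t)-J(u)),
$$
where the difference is taken under the integral signs. We compute $Q$ in Appendix \ref{appendix}. The \emph{index} of $u$ in an open set $U$ is the supremum of the dimensions of the spaces of pairs $(X,\zeta)$ supported in $U$ on which $Q$ is negative definite. We omit $U$ if $U=\R^n$. We say that $u$ is \emph{stable} in $U$ if its index in $U$ is zero. We say that $u$ is \emph{weakly stable} if $Q(X,\zeta)\geq0$ whenever $\int_{\partial\Omega}X\cdot\nu=0$. Weakly stable solutions have index at most one.

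\begin{thm}\label{main}
Let $u$ be a bounded solution of \eqref{problem} with finite index. Then either $\Omega$ is bounded or $\Omega$ contains balls of arbitrarily large radius.

Moreover, for every solution with $u$ and $d$ bounded, the index in $B_{R+R_0}(0)$ is at least $c\,|\Omega\cap B_R(0)|$ for all $R>0$. Here, $c,R_0>0$ depend only on $n$, $s$, $f$, and the bounds for $u$ and $d$.
\end{thm}

Thus, a bounded solution in a tube, a slab, or any other unbounded domain of finite inradius has infinite index, whatever the nonlinearity. We do not classify the solutions in domains of infinite inradius. For the fractional Serrin problem there are none, and the classification is complete.

\begin{coro}\label{serrin}
Let $u$ be a solution of \eqref{problem} with $f=1$. If $u$ has finite index, in particular if $u$ is weakly stable, then $\Omega$ is a ball.
\end{coro}

\begin{coro}\label{extremal}
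Let $u$ be a bounded solution of \eqref{problem} with finite index. Assume that $f(u)\geq\lambda\,u$ in $\Omega$ for some $\lambda>0$. Then $\Omega$ is bounded. It is a ball if $s>1/2$ or, more generally, if \eqref{C1} holds.
\end{coro}

The main difficulty is that the boundary condition in \eqref{problem} carries no evident information at scales larger than the radius of curvature of $\partial\Omega$. A priori, $\Omega$ might be perforated by tiny holes, with $u$ close to zero in a large region. The following estimate rules this out for stable solutions.

\begin{thm}\label{nondegeneracy}
Let $u$ be a solution of \eqref{problem}. Assume that $u$ is bounded or that $f=0$. If $x\in\partial\Omega$, $0<r\leq1$, and $u$ is stable in $B_{4r}(x)$, then
$$
\sup_{B_r(x)}u\geq c\,r^s\qquad\text{and}\qquad|\partial\Omega\cap B_r(x)|\leq c^{-1}\,r^{n-1}.
$$
Here, $c>0$ depends only on $n$, $s$, $f$, and the bound for $u$. If $f=0$, then $c=c(n,s)$ and all $r>0$ are allowed.
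\end{thm}

For minimizers of the fractional one-phase problem, nondegeneracy is due to L.~Caffarelli, J.-M.~Roquejoffre, and Y.~Sire \cite{CRS}; see \cite{EKPSS} for the finiteness of the perimeter. Stable cones have been studied by X.~Fern\'andez-Real and X.~Ros-Oton \cite{FR}, who have expressed the stability condition through the Green's function of $\Omega$. For the Laplacian, the nondegeneracy of stable solutions is a theorem of N.~Kamburov and K.~Wang \cite{KW}. To our knowledge, its fractional counterpart in arbitrary dimension has been open.

\subsection*{Outline of the arguments}
The proofs in \cite{EK,KW} use the divergence theorem and the relation between $D^2u$ and the mean curvature of $\partial\Omega$. We work instead with a formula for $Q$ as a double integral in $Du$. In Section \ref{section stability}, we test it with $\eta\,(|Du|+t\,u)$, where $\eta$ is a cutoff function. The use of $\eta\,|Du|$ goes back to P.~Sternberg and K.~Zumbrun \cite{SZ}; see \cite{CSV} for related estimates for nonlocal minimal surfaces. It controls a quantity $S$ that measures how far $Du$ is from having a constant direction. The cross term with $t\,\eta\,u$ controls the area of $\partial\Omega$.

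In Section \ref{section nondegeneracy}, we prove Theorem \ref{nondegeneracy}. If $u$ is small at unit scale, then each boundary point has a first scale at which $u$ is small. At that scale, $Du$ cannot have nearly constant direction; see Lemma \ref{first scale}. The area of $\partial\Omega$ is therefore bounded by $S$, and hence by the square of the oscillation of $u$. This makes the oscillation decay at all smaller scales, which is incompatible with the boundary condition.

In Section \ref{section proof}, we prove Theorem \ref{main}. As in \cite{EK}, polynomial volume growth provides radii at which the cost of a cutoff is small compared to the volume of $\Omega$. By nondegeneracy, $S$ is at least a fixed multiple of this volume. The resulting instability is strong enough to outweigh the nonlocal interaction between distant test functions.

\section{H\"older estimates}
We write $B_r=B_r(0)$. We fix a radially nonincreasing $\chi\in C_c^\infty(B_2)$ with $\chi=1$ in $B_1$ and $|D\chi|\leq2$, and we let $\chi_r=\chi(\,\cdot\,/r)$. We set $Du=0$ outside of $\Omega$. We let $N=Du/|Du|$ where $Du\neq0$ and $N=0$ elsewhere. In double integrals, we abbreviate
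$$
K=K(x-y),\qquad p=Du(x),\qquad\text{and}\qquad q=Du(y).
$$
We call a solution of \eqref{problem} \emph{$M$-admissible} if
$$
|u(x)-u(y)|\leq M\,|x-y|^s\quad\text{for all $x,y\in\R^n$}\qquad\text{and}\qquad|f(u)|+|f'(u)|\leq M\quad\text{in $\Omega$}.
$$
The function $u_{x,r}(y)=r^{-s}\,u(x+r\,y)$ solves \eqref{problem} with nonlinearity $t\mapsto r^sf(r^s\,t)$. It is $M$-admissible if $u$ is and $r\leq1$.

We use three estimates of X.~Ros-Oton and J.~Serra \cite[Corollary 2.5, Corollary 2.4, and Theorem 1.2]{RS}. If $\Ds v=g$ in $B_2$, then the $C^s(B_{1/2})$-norm of $v$ is controlled by $\|v\|$ and the suprema of $|v|$ and $|g|$ in $B_2$. If neither $\beta>0$ nor $\beta+2s$ is an integer, then the $C^{\beta+2s}(B_{1/2})$-norm of $v$ is controlled by $\|v\|$ and the $C^\beta(B_2)$-norms of $v$ and $g$. Finally, if $v$ solves the Dirichlet problem in a bounded smooth open set with bounded right side and zero exterior data, then $v/d^s$ is H\"older continuous up to the boundary.

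\begin{lem}\label{admissible}
A bounded solution is $M$-admissible with $M$ depending only on $n$, $s$, $f$, and the bound for $u$. If $f=0$ or $f=1$, then every solution is $M$-admissible with $M=M(n,s)$. If $f=1$, then $u$ and $d$ are bounded.
\end{lem}
\begin{proof}
Let $\beta=\sup_\Omega|f(u)|$. Consider a point of $\Omega$, which we take to be the origin, and let $r=d(0)$. In $B_r$, we write $u=h+v$, where
$$
h(y)=a_{n,s}\int_{|z|>r}\left(\frac{r^2-|y|^2}{|z|^2-r^2}\right)^s\frac{u(z)}{|y-z|^n}\,\mathrm{d}z
$$
is the Poisson integral of $u$. Since $|y-z|\leq2\,|z|$, we have $h(y)\geq2^{-n}\,(1-|y|^2/r^2)^s\,h(0)\geq0$. The torsion function of $B_r$ is $b_{n,s}\,(r^2-|y|^2)_+^s$. By the maximum principle, $|v(y)|\leq\beta\,b_{n,s}\,(r^2-|y|^2)^s$. We divide by $d(y)^s=(r-|y|)^s$ and let $y$ tend radially to a point of $\partial B_r\cap\partial\Omega$. This gives
$$
2^{s-n}\,r^{-s}\,h(0)\leq1+\beta\,b_{n,s}\,(2\,r)^s.
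$$
If $f=1$, then $v$ equals the torsion function and we also obtain $b_{n,s}\,(2\,r)^s\leq1$. In all cases, it follows that $u\leq C\,d^s$ with $C$ as in the statement. In particular, $u$ is bounded if $f=1$.

Given $x\in\Omega$, let $\rho=d(x)/4$ if $f=0$ and $\rho=\min\{d(x),1\}/4$ otherwise. Then $u(y)\leq C\,(\rho+|x-y|)^s$ for all $y$. This gives the H\"older bound if $|x-y|\geq\rho/2$. If $|x-y|<\rho/2$, we apply the interior estimate to $u_{x,\rho}$.
\end{proof}

From now on, $u$ is an $M$-admissible solution. We use $O(1)$ and $c>0$ for constants that depend only on $n$, $s$, and $M$. Constants denoted by $C$ may depend on other data, including the local geometry of $\partial\Omega$.

For $\varphi\in C_c^\infty(\R^n)$, we have
\begin{align}\label{product}
\Ds(\varphi\,u)(x)=\varphi\,f(u)+u\,\Ds\varphi-\int(\varphi(x)-\varphi(y))\,(u(x)-u(y))\,K\,\mathrm{d}y
\end{align}
in $\Omega$. The right side is bounded on bounded subsets of $\Omega$.

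\begin{lem}\label{boundary}
We have $u\in W^{1,1}_{loc}(\R^n)$. At $\partial\Omega$, $|Du|\to\infty$ and $N\to-\nu$ locally uniformly. Moreover, $W\,K\in L^1_{loc}(\R^n\times\R^n)$, where
$$
W(x,y)=|p|\,|q|\,|x-y|\,(|x-y|+|N(x)-N(y)|).
$$
\end{lem}
\begin{proof}
We work near a compact subset of $\partial\Omega$. Let $\varphi\in C_c^\infty(\R^n)$ equal $1$ near this set. By \eqref{product}, $\varphi\,u$ solves a Dirichlet problem with bounded right side in a bounded smooth open subset of $\Omega$ that agrees with $\Omega$ near $\spt\varphi$. Hence $|u-d^s|\leq C\,d^{s+\alpha}$ for some $\alpha\in(0,s)$. Iterating the interior estimates for $u_{x,d(x)/4}$, we obtain $|D^3u|\leq C\,d^{s-3}$. By interpolation, after decreasing $\alpha$,
$$
|D^j(u-d^s)|\leq C\,d^{s+\alpha-j}\qquad\text{for $j=0,1,2$}.
$$
Thus $|Du|$ is comparable to $d^{s-1}$, $|N-Dd|\leq C\,d^\alpha$, and $|DN|\leq C\,d^{\alpha-1}$. This proves the first assertions.

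Let $x,y\in\Omega$ be close to each other and to $\partial\Omega$, with $d(x)\leq d(y)$. Distinguishing whether or not $|x-y|\leq d(y)/2$, we find that
$$
|x-y|+|N(x)-N(y)|\leq C\,d(y)^{\alpha-s}\,|x-y|^s.
$$
Therefore, $W\,K\leq C\,d(x)^{s-1}\,d(y)^{\alpha-1}\,|x-y|^{1-n-s}$. Integrating in $x$ along the level sets of $d$, we obtain at most
$$
C\,d(y)^{\alpha-1}\int_0^{d(y)}a^{s-1}\,(d(y)-a)^{-s}\,\mathrm{d}a\leq C\,d(y)^{\alpha-1},
$$
which is locally integrable. On compact subsets of $\Omega$, we have $W\leq C\,|x-y|^2$ because $|p|\,|N(x)-N(y)|\leq2\,|p-q|$. Away from the diagonal, we use that $Du\in L^1_{loc}$.
\end{proof}

Let $E(v,w)=\frac12\iint(v(x)-v(y))\,(w(x)-w(y))\,K$.

\begin{lem}\label{weak}
Let $\xi$ be a bounded function of bounded variation with compact support. Then
\begin{align}\label{BV}
|E(u,\xi)|\leq O(1)\left(\int|\xi|\right)^{1-s}\left(\int|D\xi|\right)^s
\end{align}
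and
\begin{align}\label{flux}
E(u,\xi)=\int_\Omega f(u)\,\xi-\int_{\R^n\setminus\Omega}(K*u)\,\xi.
\end{align}
If $\eta\in C_c^\infty(\R^n)$ satisfies $0\leq\eta\leq1$ and $|D\eta|\leq4$ and if $u\leq O(1)$ on $\spt\eta$, then
\begin{align}\label{caccioppoli}
E(\eta\,u,\eta\,u)\leq O(1)\int_{\spt\eta}u.
\end{align}
\end{lem}
\begin{proof}
The estimate \eqref{BV} follows from the H\"older bound for $u$ and
$$
\int|\xi(x+z)-\xi(x)|\,\mathrm{d}x\leq\min\left\{2\int|\xi|,\ |z|\int|D\xi|\right\}.
$$
The function $1_\Omega\,\xi$ is an $L^1$-limit of functions in $C_c^\infty(\Omega)$ with bounded total variation. By \eqref{BV}, $E(u,1_\Omega\,\xi)=\int_\Omega f(u)\,\xi$. Since $u=0$ outside of $\Omega$, the definition of $E$ shows that $E(u,\xi-1_\Omega\,\xi)$ is the second term in \eqref{flux}. Taking $\xi=\eta^2\,u$, we obtain
$$
E(\eta\,u,\eta\,u)=\int\eta^2\,u\,f(u)+\frac12\iint(\eta(x)-\eta(y))^2\,u(x)\,u(y)\,K.
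$$
This implies \eqref{caccioppoli}, because $\int\min\{1,|z|^2\}\,u(x+z)\,K(z)\,\mathrm{d}z=O(1)$ for $x\in\spt\eta$.
\end{proof}

\section{Stability and almost stability}\label{section stability}
For small $\tau>0$, the kernel $K_\tau=(\chi_{1/\tau}-\chi_\tau)\,K$ is smooth and compactly supported, and
\begin{align}\label{kernel}
|D^jK_\tau(z)|\leq O(1)\,|z|^{-j}\,K(z)\qquad\text{for $j=0,1,2$}.
\end{align}
We write $\iint^*G\,K=\lim_{\tau\to0}\iint G\,K_\tau$. Given a vector field $X$, let
$$
I_X=(X(x)\cdot p)\,(X(x)\cdot q)+(X(y)\cdot p)\,(X(y)\cdot q)-2\,(X(x)\cdot p)\,(X(y)\cdot q).
$$
With $Z=X(x)-X(y)$, we have $I_X=(X(x)\cdot p)\,(Z\cdot q)-(X(y)\cdot q)\,(Z\cdot p)$. Consequently,
\begin{align}\label{lipschitz}
|I_X|\leq C\,W,
\end{align}
where $C$ depends only on the supremum and the Lipschitz constant of $X$. If $X$ is bounded and compactly supported, then
\begin{align}\label{far}
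\frac12\iint^*I_X\,K_\infty=\int(X\cdot Du)\,X\cdot D(K_\infty*u)-\iint(X(x)\cdot p)\,(X(y)\cdot q)\,K_\infty,
\end{align}
where $K_\infty=(1-\chi)\,K$. In view of Lemma \ref{boundary}, $\iint^*I_X\,K$ exists for every $X\in C_c^\infty(\R^n,\R^n)$.

Let $L=\Ds-f'(u)$. We show in Appendix \ref{appendix} that
\begin{align}\label{Q}
Q(X,\zeta)=\frac12\iint^*I_X\,K+\int_\Omega(\zeta\,u-2\,X\cdot Du)\,L(\zeta\,u)-2\,\gamma\int_{\partial\Omega}\zeta\,X\cdot\nu.
\end{align}
Pairs with disjoint supports are not $Q$-orthogonal. For this reason, we relax the notion of stability. Given $\varepsilon\geq0$, we say that $u$ is \emph{$\varepsilon$-stable} in $U$ if
$$
Q(X,\zeta)\geq-\varepsilon\left(\int|\zeta\,u-X\cdot Du|\right)^2
$$
for all $(X,\zeta)$ supported in $U$. In this case, $u_{x,r}$ is $(r^{n+2s}\,\varepsilon)$-stable in $r^{-1}\,(U-x)$.

For $\eta\in C_c^\infty(\R^n)$ with $\eta\geq0$, let
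$$
S(\eta)=\iint\eta(x)\,\eta(y)\,(|p|\,|q|-p\cdot q)\,K\qquad\text{and}\qquad T(\eta)=\frac12\iint^*(\eta(x)-\eta(y))^2\,p\cdot q\,K.
$$
The integrand of $S(\eta)$ is nonnegative. We write $S(U)$ for the same integral with $1_U$ in place of $\eta$.

\begin{lem}\label{cutoff}
For every $a\in\R$,
$$
|T(\eta)|\leq O(1)\sup|D\eta|^2\int_{\spt\eta}\bigg(\int_{B_2(x)}(u(x)-u(y))^2\,K\,\mathrm{d}y+|u(x)-a|\int_{\R^n\setminus B_1(x)}|u(y)-a|\,K\,\mathrm{d}y\bigg)\mathrm{d}x.
$$
\end{lem}
\begin{proof}
Let $P=\sum_i\partial_{x_i}\partial_{y_i}$. In the sense of distributions,
$$
p\cdot q=-\tfrac12\,P\big((u(x)-u(y))^2\big)=P\big((u(x)-a)\,(u(y)-a)\big).
$$
We use the first expression with the kernel $k=\chi\,K_\tau$ and the second with $k=(1-\chi)\,K_\tau$, and we integrate by parts. By \eqref{kernel}, $|P((\eta(x)-\eta(y))^2\,k)|\leq O(1)\sup|D\eta|^2\,K$. The left side vanishes unless $x-y\in\spt k$ and one of $x,y$ lies in $\spt\eta$.
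\end{proof}

\begin{prop}\label{key}
Assume that $u$ is $\varepsilon$-stable in $U$. Let $\eta\in C_c^\infty(U)$ with $\eta\geq0$ and let $t\geq0$. Then
$$
S(\eta)+2\,\gamma\,t\int_{\partial\Omega}\eta^2\leq T(\eta)+\int_\Omega(2\,t\,|Du|+t^2\,u)\,\eta\,L(\eta\,u)+\varepsilon\left(\int\eta\,(|Du|+t\,u)\right)^2.
$$
\end{prop}
\begin{proof}
For every function $\vartheta$,
\begin{align}\label{algebra}
I_{\vartheta N}=(\vartheta(x)-\vartheta(y))^2\,p\cdot q-2\,\vartheta(x)\,\vartheta(y)\,(|p|\,|q|-p\cdot q).
\end{align}
Formally, the assertion follows from \eqref{Q} with $X=\eta\,N$ and $\zeta=-t\,\eta$. Since $N$ is not smooth, we have to approximate.

Let $e$ be the gradient of the signed distance to $\partial\Omega$ that is positive in $\Omega$. Let $\Sigma$ be the set of points of $\partial\Omega$ within distance $3$ of $\spt\eta$. We choose a neighborhood $U'$ of $\Sigma$ in which $e$ is a smooth unit vector field with bounded derivatives and such that $|Du|\geq1$ in $U'\cap\Omega$. Let $\kappa\in C_c^\infty(U')$ with $0\leq\kappa\leq1$ and $\kappa=1$ near $\Sigma$.

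For $k\geq4$, let $m_k$ be a symmetric mollification of $\sigma\mapsto\max\{\sigma,1-2/k\}$ at scale $1/k$. Then $m_k$ is positive and convex, $m_k(\sigma)=\sigma$ for $\sigma\geq1-1/k$, and $m_k$ is constant for $\sigma\leq1-3/k$. Moreover, $0\leq m_k'\leq1$, $m_k''\leq C\,k$, and $m_k(\sigma)-\sigma\,m_k'(\sigma)\geq0$. With $\sigma=e\cdot N$, let
$$
Y_k=m_k'(\sigma)\,e+(m_k(\sigma)-\sigma\,m_k'(\sigma))\,N\qquad\text{and}\qquad X_k=\eta\,\kappa\,Y_k+\eta\,(1-\kappa)\,(1-\chi(k\,Du))\,N
$$
in $\Omega$. Let $X_k=\eta\,\kappa\,e$ outside of $\Omega$. By Lemma \ref{boundary}, $X_k=\eta\,e$ near $\partial\Omega$. Thus $X_k\in C_c^\infty(U,\R^n)$ and $X_k\cdot\nu=-\eta$. The fields $X_k$ are uniformly bounded and converge to $\eta\,N$ pointwise in $\Omega$.

We claim that, with $C$ independent of $k$,
\begin{align}\label{domination}
I_{X_k}\leq C\,(W+|x-y|^2)\qquad\text{if $|x-y|\leq2$}.
\end{align}
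It suffices to consider $x,y\in\Omega$ that are close to each other and to $\spt\eta$. There are three cases.

First, assume that $x$ and $y$ are close to $\partial\Omega$, so that $\kappa=1$ near both points. For unit vectors $\xi$, let $G(x,\xi)=\eta(x)\,m_k(e(x)\cdot\xi)\geq0$. We have $X_k(x)\cdot N(x)=G(x,N(x))$ and, by convexity,
$$
X_k(x)\cdot\xi\leq\eta\,\big(m_k(\sigma)+m_k'(\sigma)\,(e\cdot\xi-\sigma)\big)\leq G(x,\xi).
$$
With $g(\xi)=G(x,\xi)-G(y,\xi)$, it follows that
\begin{align}\label{convex}
I_{X_k}\leq|p|\,|q|\,\big(G(x,N(x))\,g(N(y))-G(y,N(y))\,g(N(x))\big).
\end{align}
The functions $G$, $D_xG$, $D_\xi G$, and $D_xD_\xi G$ are bounded independently of $k$, where $D_\xi$ is the derivative along the unit sphere. Indeed, for a unit vector $v\perp\xi$, the only term that involves $m_k''$ is
$$
\eta\,m_k''(e\cdot\xi)\,(\partial_ie\cdot\xi)\,(e\cdot v)=\eta\,m_k''(e\cdot\xi)\,(\partial_ie\cdot(\xi-e))\,((e-\xi)\cdot v),
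$$
and $|\xi-e|^2\leq6/k$ where $m_k''(e\cdot\xi)\neq0$. Thus, the right side of \eqref{convex} is at most $C\,W$.

Second, assume that $x,y\in U'$ stay away from $\partial\Omega$. Both $|D\sigma|$ and $|e-\sigma\,N|$ are then at most $C\,|e-N|$. As above, it follows that $DX_k$ is bounded independently of $k$, and \eqref{lipschitz} applies.

Third, assume that $x,y\notin\spt\kappa$ stay away from $\partial\Omega$. If $\chi(k\,p)\neq\chi(k\,q)$, then $\min\{|p|,|q|\}\leq2/k$. Therefore,
$$
(\chi(k\,p)-\chi(k\,q))^2\,|p|\,|q|\leq20\,|p-q|^2\leq C\,|x-y|^2,
$$
and \eqref{domination} follows from \eqref{algebra}. This proves the claim.

We split $K=\chi\,K+K_\infty$. For the first part, we use \eqref{domination}, Lemma \ref{boundary}, and Fatou's lemma. For the second part, we use \eqref{far} and dominated convergence. In view of \eqref{algebra},
$$
\limsup_{k\to\infty}\frac12\iint^*I_{X_k}\,K\leq T(\eta)-S(\eta).
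$$
The other terms in the $\varepsilon$-stability inequality for $(X_k,-t\,\eta)$ converge by dominated convergence.
\end{proof}

\section{Nondegeneracy}\label{section nondegeneracy}
We measure the oscillation of a function $v$ by the seminorm
$$
\omega(v)=\left(\iint_{B_6\times B_6}(v(x)-v(y))^2\,K\right)^{1/2}+\inf_{a\in\R}\|v-a\|.
$$
Let $\varepsilon_0=\frac12\inf_{B_8}K$.

\begin{lem}\label{local}
Assume that $u$ is $\varepsilon_0$-stable in $B_4$ and that $u(0)\leq1$. Let $m=\sup_{B_{12}}u$. Then
$$
S(B_2)\leq O(1)\,\omega(u)^2\qquad\text{and}\qquad\int_{B_2}|Du|+|\partial\Omega\cap B_2|\leq O(1)\,\sqrt m.
$$
\end{lem}
\begin{proof}
Note that $m+\|u\|=O(1)$. We may assume that $m>0$. Let $\eta=\chi_2$ and $b=\int\eta\,|Du|$. By Lemma \ref{cutoff}, by \eqref{caccioppoli} for $\chi_6$, and since $\int\eta\,Du=-\int(u-a)\,D\eta$ for every $a$,
$$
|T(\eta)|+\left|\int\eta\,Du\right|^2\leq O(1)\min\{\omega(u)^2,m\}.
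$$
By the choice of $\varepsilon_0$ and Proposition \ref{key} with $t=0$,
$$
2\,\varepsilon_0\left(b^2-\left|\int\eta\,Du\right|^2\right)\leq S(\eta)\leq T(\eta)+\varepsilon_0\,b^2.
$$
Hence $S(\eta)+b^2\leq O(1)\min\{\omega(u)^2,m\}$. By \eqref{product}, $L(\eta\,u)=O(1)$ in $\Omega\cap B_4$. Proposition \ref{key} with $t=\sqrt m$ now gives $\sqrt m\,|\partial\Omega\cap B_2|\leq O(1)\,m$.
\end{proof}

Let $A_0$ be the area of an $(n-1)$-dimensional disk of radius $1/2$. We fix $\delta=\delta(n,s,M)\in(0,1)$ such that, in Lemma \ref{local}, $m\leq\delta$ implies $|\partial\Omega\cap B_2|\leq A_0$.

\begin{lem}\label{first scale}
There is $c>0$ with the following property. If $u$ is $\varepsilon_0$-stable in $B_4$, $0\in\partial\Omega$, and
$$
\sup_\Omega|f(u)|\leq c,\qquad\sup_{B_{12}}u\leq\delta,\qquad\sup_{B_{1/2}}u\geq\frac\delta{24},
$$
then $S(B_1)\geq c$.
\end{lem}
\begin{proof}
If not, there are $M$-admissible solutions $u_k$, with domains $\Omega_k$ and nonlinearities $f_k$, for which the statement fails with $c=1/k$. After passing to a subsequence, $u_k\to v$ locally uniformly and $\|u_k-v\|\to0$. Note that $v\geq0$, $v(0)=0$, and $\sup_{B_{1/2}}v>0$.

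Since $K$ is bounded below in $B_2$, we have $\big(\int_{B_1}|Du_k|\big)^2-\big|\int_{B_1}Du_k\big|^2\to0$. Thus, there are unit vectors $e_k$ with $\int_{B_1}(|Du_k|-e_k\cdot Du_k)\to0$. We may assume that $e_k\to e$. By Lemma \ref{local}, $\int_{B_1}|Du_k|$ is bounded. The Cauchy--Schwarz inequality gives
$$
\int_{B_1}\big|Du_k-|Du_k|\,e\big|\to0.
$$
It follows that, in $B_1$, $v$ is a nondecreasing function of $x\cdot e$. Hence, there is $t_0\in[0,1/2)$ such that
$$
v=0\text{ in }B^-=B_1\cap\{x\cdot e<t_0\}\qquad\text{and}\qquad v>0\text{ in }B^+=B_1\cap\{x\cdot e>t_0\}.
$$

Since $|\partial\Omega_k\cap B_1|\leq A_0$, a subsequence of $\Omega_k\cap B_1$ converges in $L^1$ to a set $\Omega_\infty\supset B^+$ whose perimeter in $B_1$ is at most $A_0$. If $B_{12\rho}(y)\subset B^-$, then Lemma \ref{local} for $(u_k)_{y,\rho}$ shows that $|\partial\Omega_k\cap B_{2\rho}(y)|\to0$. Thus, $\Omega_\infty$ has no perimeter in $B^-$. Up to a null set, $\Omega_\infty$ is therefore $B^+$ or $B_1$. The perimeter of $B^+$ in $B_1$ exceeds $A_0$. We conclude that $|B_1\setminus\Omega_k|\to0$.

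Let $\varphi\in C_c^\infty(B^-)$ be nonnegative and not identically zero. By \eqref{flux} and \eqref{BV},
$$
\int u_k\,\Ds\varphi=\int_{\Omega_k}f_k(u_k)\,\varphi+E(u_k,1_{\R^n\setminus\Omega_k}\,\varphi)\to0.
$$
This is impossible, since $\int v\,\Ds\varphi=-\iint v(x)\,\varphi(y)\,K<0$.
\end{proof}

\begin{lem}\label{area}
There is $c>0$ with the following property. If $u$ is $\varepsilon_0$-stable in $B_4$ and $\sup_{B_3}u+\sup_\Omega|f(u)|\leq c$, then
$$
|\partial\Omega\cap B_1|\leq O(1)\,\omega(u)^2.
$$
\end{lem}
\begin{proof}
Let $x\in\partial\Omega\cap B_1$. The function $g(r)=r^{-s}\sup_{B_{12r}(x)}u$ is continuous. By the boundary condition in \eqref{problem}, $g(r)\to12^s>\delta$ as $r\to0$. If $c$ is small, then $g(1/10)\leq\delta$. Let $r(x)\leq1/10$ be the least $r>0$ with $g(r)\leq\delta$. Since $g(r(x)/24)>\delta$, Lemma \ref{first scale} applies to $u_{x,r(x)}$. Scaling back, we find that $r(x)^{n-2}\leq O(1)\,S(B_{r(x)}(x))$. By Lemma \ref{local} for $u_{x,5r(x)}$,
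$$
|\partial\Omega\cap B_{5r(x)}(x)|\leq O(1)\,r(x)^{n-1}\leq O(1)\,S(B_{r(x)}(x)).
$$
By the Vitali covering lemma, there are disjoint balls $B_{r(x_i)}(x_i)\subset B_2$ such that the balls $B_{5r(x_i)}(x_i)$ cover $\partial\Omega\cap B_1$. Summing over $i$, we obtain $|\partial\Omega\cap B_1|\leq O(1)\,S(B_2)$. We conclude with Lemma \ref{local}.
\end{proof}

\begin{lem}\label{decay}
There are $\theta\in(0,1/12)$, $\sigma>0$, and $C_1>0$, depending only on $n$, $s$, and $M$, with the following property. Assume that $u$ is $\varepsilon_0$-stable in $B_4$, $0\in\partial\Omega$, $\omega(u)\leq\sigma$, and $\beta=\sup_\Omega|f(u)|\leq\sigma$. Then
$$
\omega(u_{0,\theta})\leq\tfrac12\,\omega(u)+C_1\,\beta.
$$
\end{lem}
\begin{proof}
Let $\mu=\|u\|+\sup_{B_3}u$. Since $u(0)=0$ and $u$ is $M$-admissible, the Arzel\`a--Ascoli theorem shows that $\mu\to0$ as $\sigma\to0$, uniformly in $u$. In particular, we may assume that Lemma \ref{area} applies.

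We claim that $u=h+w$, where $w\in H^s(\R^n)$ vanishes outside of $B_1$,
\begin{align}\label{w}
E(w,w)\leq O(1)\,(\mu\,\omega(u)^2+\beta^2),
\end{align}
and $h$ either vanishes in $B_{1/2}$ or is $s$-harmonic in $B_1$.

If $|\Omega\cap B_1|\leq|B_1|/2$, then $|\Omega\cap B_1|\leq O(1)\,\omega(u)^2$ by Lemma \ref{area} and the relative isoperimetric inequality. We take $w=\chi_{1/2}\,u$ and use \eqref{caccioppoli}.

Otherwise, $|B_1\setminus\Omega|\leq O(1)\,\omega(u)^2$. By the trace inequality, the perimeter of $B_1\setminus\Omega$ in $\R^n$ obeys the same bound. By \eqref{flux} and \eqref{BV} with $\xi=1_{B_1\setminus\Omega}$,
$$
\int_{B_1\setminus\Omega}K*u\leq O(1)\,\omega(u)^2.
$$
Note that $u\in H^s_{loc}(\R^n)$ by \eqref{caccioppoli}. Let $h$ be the function that is $s$-harmonic in $B_1$ and equals $u$ outside of $B_1$, and let $w=u-h\in H^s(\R^n)$. By the Poisson formula, $0\leq h\leq O(1)\,\mu$ in $B_1$. The identity \eqref{flux} holds for $\xi=w$, since $w$ is a limit in $H^s$ and almost everywhere of uniformly bounded functions in $C_c^\infty(B_1)$. Using the Poincar\'e inequality, we obtain
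$$
E(w,w)=E(u,w)=\int_\Omega f(u)\,w+\int_{B_1\setminus\Omega}(K*u)\,h\leq O(1)\,\beta\,E(w,w)^{1/2}+O(1)\,\mu\,\omega(u)^2.
$$
This proves the claim.

In both cases, $|h(0)-a|+\sup_{B_{1/2}}|Dh|\leq O(1)\,\|h-a\|$ for every $a\in\R$. In the second case, this is the interior estimate for $s$-harmonic functions. Since $\|w\|\leq O(1)\,E(w,w)^{1/2}$,
$$
\Lambda=\|h-h(0)\|+\sup_{B_{1/2}}|Dh|\leq O(1)\,\big(\omega(u)+E(w,w)^{1/2}\big).
$$
Fix $\alpha$ with $s<\alpha<\min\{1,2s\}$ and let $\theta<1/12$. The first term of $\omega(h_{0,\theta})$ is at most $O(1)\,\theta^{1-s}\,\Lambda$. Since $|h(x)-h(0)|\leq\Lambda\,|x|^\alpha$ in $B_{1/2}$, the second term is at most
$$
\theta^s\int\frac{|h(x)-h(0)|}{(\theta+|x|)^{n+2s}}\,\mathrm{d}x\leq O(1)\,(\theta^{\alpha-s}+\theta^s)\,\Lambda.
$$
Moreover, $\omega(w_{0,\theta})\leq C(\theta)\,E(w,w)^{1/2}$. Together with \eqref{w}, these estimates give
$$
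\omega(u_{0,\theta})\leq O(1)\,\theta^{\alpha-s}\,\omega(u)+C(\theta)\,(\sqrt\mu\,\omega(u)+\beta),
$$
where $C(\theta)$ depends only on $\theta$, $n$, $s$, and $M$. We choose first $\theta$ and then $\sigma$ sufficiently small.
\end{proof}

\begin{prop}\label{lower bound}
If $u$ is $\varepsilon_0$-stable in $B_4$ and $0\in\partial\Omega$, then $\sup_{B_1}u\geq c$.
\end{prop}
\begin{proof}
Let $r_0\in(0,1]$ be such that $(1+2\,C_1)\,M\,r_0^s\leq\sigma$. Suppose that $\omega(u_{0,r})\leq\sigma$ for some $r\leq r_0$, and let $\omega_k=\omega(u_{0,\theta^kr})$. By Lemma \ref{decay} and induction,
$$
\omega_k\leq\sigma\qquad\text{and}\qquad\omega_{k+1}\leq\tfrac12\,\omega_k+C_1\,M\,(\theta^k\,r)^s
$$
for all $k\geq0$. Thus $\omega_k\to0$. However, by the boundary condition in \eqref{problem}, $u_{0,\theta^kr}$ converges locally uniformly to the nonconstant function $x\mapsto(-x\cdot\nu(0))_+^s$. This contradiction shows that $\omega(u_{0,r})>\sigma$ for all $r\leq r_0$.

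By \eqref{caccioppoli} and the H\"older bound, for every $R\geq12$,
$$
\omega(u_{0,r})\leq O(1)\,\Big(\big(\sup_{B_R}u_{0,r}\big)^{1/2}+\sup_{B_R}u_{0,r}+R^{-s}\Big).
$$
We fix $R$ so large that the last term contributes at most $\sigma/2$ and take $r=\min\{r_0,1/R\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondegeneracy}]
By Lemma \ref{admissible}, $u_{x,r}$ is $M$-admissible for $r\leq1$, and for all $r>0$ if $f=0$. We apply Proposition \ref{lower bound} and Lemma \ref{local} to $u_{x,r}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{section proof}

\begin{prop}\label{radius}
Assume that $u\leq M$ and $d\leq M$. There are $R_0,\varepsilon>0$, depending only on $n$, $s$, and $M$, such that $u$ is not $\varepsilon$-stable in $B_{R_0}(x)$ for any $x\in\Omega$.
\end{prop}
\begin{proof}
Let $\ell=M+2$. We will choose $R_1\geq\ell+4$, then $R_0\geq10\,R_1$, and then $\varepsilon\leq\varepsilon_0$. Suppose that $0\in\Omega$ and that $u$ is $\varepsilon$-stable in $B_{R_0}$.

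Let $y\in\Omega\cap B_{R_0/2}$ and let $z$ be a nearest point of $\partial\Omega$. By Proposition \ref{lower bound}, $\sup_{B_1(z)}u\geq c$, while $u(z)=0$. The H\"older bound and the Poincar\'e inequality imply that
\begin{align}\label{density}
|\Omega\cap B_\ell(y)|\geq c\qquad\text{and}\qquad\int_{B_\ell(y)}|Du|\geq c.
\end{align}

Let $V(r)=|\Omega\cap B_r|$. We have $V(R_1)\geq c$ and $V(r)\leq|B_1|\,r^n$. Hence, there are an integer $j$, depending only on $R_1$, $n$, $s$, and $M$, and a radius $R\in\{R_1,10\,R_1,\dots,10^j\,R_1\}$ with
$$
V(10\,R)\leq10^{n+1}\,V(R).
$$
We take $R_0=10^{j+1}\,R_1$ and abbreviate $V=V(10\,R)$.

Let $\eta=\chi_{2R}$ and $b=\int\eta\,|Du|$. Integrating the second estimate in \eqref{density} over $y\in\Omega\cap B_R$, we obtain
\begin{align}\label{b}
b\geq c\,V.
\end{align}
By Lemma \ref{cutoff} with $a=0$ and by \eqref{caccioppoli} for $\chi_{5R}$,
\begin{align}\label{T}
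|T(\eta)|\leq O(1)\,R^{-2}\,V\leq O(1)\,R^{-2}\,\frac{b^2}V.
\end{align}

We now bound $S(\eta)$ from below. Given $\rho\geq1$, let $\varphi=\chi_\rho/\int\chi_\rho$. Since $\eta\,Du=D(\eta\,u)-u\,D\eta$,
$$
\int|\varphi*(\eta\,Du)|\leq O(1)\,(\rho^{-1}+R^{-1})\,V.
$$
By \eqref{b}, we can fix $\rho=\rho(n,s,M)$ such that the right side is at most $b/2$ whenever $R_1\geq\rho$. The function
$$
g=\varphi*(\eta\,|Du|)-|\varphi*(\eta\,Du)|
$$
is then nonnegative and satisfies $\int g\geq b/2$. It vanishes outside of the $2\rho$-neighborhood of $\Omega\cap B_{4R}$. Applying the first estimate in \eqref{density} to a maximal $2\ell$-separated subset of $\Omega\cap B_{4R}$, we see that this neighborhood has volume at most $O(1)\,V$. Since $K\geq c\,\varphi*\varphi$,
\begin{align}\label{S}
S(\eta)\geq c\int\Big((\varphi*(\eta\,|Du|))^2-|\varphi*(\eta\,Du)|^2\Big)\geq c\int g^2\geq c\,\frac{b^2}V.
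\end{align}

Proposition \ref{key} with $t=0$ gives $S(\eta)\leq T(\eta)+\varepsilon\,b^2$. By \eqref{T} and \eqref{S},
$$
c\leq O(1)\,R_1^{-2}+\varepsilon\,|B_{R_0}|.
$$
This fails if $R_1$ is sufficiently large and $\varepsilon$ is then sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $u$ and $d$ are bounded. By Lemma \ref{admissible}, Proposition \ref{radius} applies for a suitable $M$. Let $\Lambda\geq4\,R_0$ and let $x_1,\dots,x_k\in\Omega$ have mutual distances at least $\Lambda$. For each $i$, there is $v_i=(X_i,\zeta_i)$ supported in $B_{R_0}(x_i)$ such that
$$
Q(v_i)<-\varepsilon\,b_i^2,\qquad\text{where}\qquad\psi_i=\zeta_i\,u-X_i\cdot Du\quad\text{and}\quad b_i=\int|\psi_i|.
$$
For $i\neq j$, the supports are disjoint. By \eqref{Q}, the bilinear form associated with $Q$ satisfies
$$
|Q(v_i,v_j)|=\left|\iint\psi_i(x)\,\psi_j(y)\,K\right|\leq O(1)\,|x_i-x_j|^{-n-2s}\,b_i\,b_j.
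$$
Moreover, $\sum_{j\neq i}|x_i-x_j|^{-n-2s}\leq O(1)\,\Lambda^{-n-2s}$ for each $i$. If $\Lambda=\Lambda(n,s,M)$ is large, it follows that
$$
Q\Big(\sum_ia_i\,v_i\Big)\leq\sum_ia_i^2\,(Q(v_i)+\varepsilon\,b_i^2)<0
$$
for all $a\in\R^k\setminus\{0\}$. Thus, the index of $u$ in $\bigcup_iB_{R_0}(x_i)$ is at least $k$.

If $\Omega$ is unbounded, then $k$ can be arbitrarily large. This proves the first assertion. The second follows because a maximal $\Lambda$-separated subset of $\Omega\cap B_R$ has at least $|\Omega\cap B_R|/|B_\Lambda|$ elements.
\end{proof}

\begin{proof}[Proof of Corollary \ref{serrin}]
By Lemma \ref{admissible}, $u$ and $d$ are bounded. By Theorem \ref{main}, $\Omega$ is bounded. Since $\partial\Omega$ is smooth and $f=1$, \eqref{C1} holds; see \cite{Grubb}. By the theorem of M.~Fall and S.~Jarohs \cite{FJ}, $\Omega$ is a ball.
\end{proof}

\begin{proof}[Proof of Corollary \ref{extremal}]
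The function $\Ds\chi$ is continuous, and it is negative wherever $\chi=0$. Hence $\Ds\chi\leq C\,\chi$ for some $C=C(n,s)$. If $B_{2r}(x)\subset\Omega$ and $\varphi=\chi_r(\,\cdot-x)$, then
$$
\lambda\int u\,\varphi\leq\int f(u)\,\varphi=\int u\,\Ds\varphi\leq C\,r^{-2s}\int u\,\varphi.
$$
Thus $d$ is bounded. We conclude with Theorem \ref{main} and \cite{FJ}.
\end{proof}

\appendix
\section{First and second variation}\label{appendix}
Let $u$ be an $M$-admissible solution of \eqref{problem}. Let $X\in C_c^\infty(\R^n,\R^n)$ have flow $\Phi_t$ and let $\zeta\in C_c^\infty(\R^n)$.

We use the following identity of S.~Djitte, M.~Fall, and T.~Weth \cite[Theorem 1.3]{DFW}. Let $\Omega'$ be a bounded open set of class $C^{1,1}$. Let $v,w\in H^s(\R^n)$ vanish outside of $\Omega'$, with $\Ds v$ and $\Ds w$ bounded and smooth in $\Omega'$. Then, with $d$ and $\nu$ referring to $\Omega'$,
\begin{align}\label{pohozaev}
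\frac{d}{dt}\bigg|_{t=0}E(v\circ\Phi_t^{-1},w\circ\Phi_t^{-1})=-\int_{\Omega'}\big(X\cdot Dv\,\Ds w+X\cdot Dw\,\Ds v\big)-\gamma\int_{\partial\Omega'}\frac{v\,w}{d^{2s}}\,X\cdot\nu.
\end{align}
This identity extends to $\Omega'=\Omega$, $v=u$, and $w\in\{u,\zeta\,u\}$, where the value at $t=0$ is subtracted under the integral sign. Indeed, let $\varphi\in C_c^\infty(\R^n)$ equal $1$ near $\spt X\cup\spt\zeta$. By \eqref{product} and \eqref{caccioppoli}, \eqref{pohozaev} applies to $\varphi\,u$ and $\zeta\,u$ in a bounded smooth open subset of $\Omega$. The remainder $(1-\varphi)\,u$ is not moved by $\Phi_t$. It enters only through terms of the form $\int(v\circ\Phi_t^{-1}-v)\,\Ds((1-\varphi)\,u)$. The second factor is smooth near $\spt X$, so these terms can be differentiated directly.

\begin{lem}\label{first variation}
We have $\frac{d}{dt}\big|_{t=0}(J(u\circ\Phi_t^{-1})-J(u))=0$.
\end{lem}
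\begin{proof}
By \eqref{pohozaev}, the derivative equals
$$
-\int f(u)\,X\cdot Du-\frac\gamma2\int_{\partial\Omega}X\cdot\nu-\int F(u)\,\dv X+\frac\gamma2\int_\Omega\dv X.
$$
This vanishes by the divergence theorem.
\end{proof}

\begin{lem}
The second variation $Q$ is given by \eqref{Q}.
\end{lem}
\begin{proof}
Let $j(t,a)=J(((1+a\,\zeta)\,u)\circ\Phi_t^{-1})-J(u)$ for small $t$ and $a$. Then $Q(X,\zeta)=j_{tt}+2\,j_{ta}+j_{aa}$ at $(0,0)$. We have $j_{aa}(0,0)=\int_\Omega\zeta\,u\,L(\zeta\,u)$ and
$$
j_a(t,0)=E(u\circ\Phi_t^{-1},(\zeta\,u)\circ\Phi_t^{-1})-\int f(u)\,\zeta\,u\,\det D\Phi_t.
$$
By \eqref{pohozaev} and an integration by parts,
$$
j_{ta}(0,0)=-\int_\Omega X\cdot Du\,L(\zeta\,u)-\gamma\int_{\partial\Omega}\zeta\,X\cdot\nu.
$$

It remains to compute $j_{tt}$. Let $\Psi_t$ be the flow of $(\dv X)\,X$. For a functional $\mathcal F$, let
$$
\mathcal D\mathcal F=\frac{d^2}{dt^2}\bigg|_{t=0}\mathcal F(u\circ\Phi_t^{-1})-\frac{d}{dt}\bigg|_{t=0}\mathcal F(u\circ\Psi_t^{-1}).
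$$
By Lemma \ref{first variation}, $j_{tt}(0,0)=\mathcal DJ$. Since $\partial_t^2|_{t=0}\det D\Phi_t=\dv((\dv X)\,X)$, the two local terms of $J$ do not contribute to $\mathcal DJ$.

Let $E_\tau$ be defined like $E$ with $K_\tau$ in place of $K$, and let $\mathcal F_\tau(v)=\frac12\,E_\tau(v,v)$. Assume for the moment that $u$ is an arbitrary smooth function, and let $\psi=X\cdot Du$. The first two derivatives of $u\circ\Phi_t^{-1}$ at $t=0$ are $-\psi$ and $X\cdot D\psi$. Using the translation invariance of $E_\tau$, we obtain
$$
\mathcal D\mathcal F_\tau=E_\tau(\psi,\psi)+E_\tau(u,\dv(\psi\,X))=E_\tau(\psi,\psi)-\sum_{i=1}^nE_\tau(\partial_iu,\psi\,X_i)=\frac12\iint I_X\,K_\tau.
$$
After a change of variables, $\mathcal D\mathcal F_\tau$ involves no derivatives of $u$. By mollification, the equality of the first and the last expression therefore holds for our solution $u\in C(\R^n)\cap W^{1,1}_{loc}(\R^n)$.

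Finally, we let $\tau\to0$. Let $B$ be a ball that contains $\spt X$. For the part $\chi\,K_\tau$ of the kernel, we change variables and differentiate in $t$. By \eqref{kernel}, the resulting integrands are supported in a fixed compact set and bounded by $C\,(u(x)-u(y))^2\,K$, which is locally integrable. For the part $(1-\chi)\,K_\tau$, we first expand the square. The resulting integrands are bounded by $C\,1_B(x)\,(1+u(y))\,(1+|y|)^{-n-2s}$. By dominated convergence, $\mathcal D\mathcal F_\tau\to\mathcal DJ$. Thus $j_{tt}(0,0)=\frac12\iint^*I_X\,K$.
\end{proof}

\end{document}
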